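\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fh}{\mathfrak h}
\newcommand{\vol}{\operatorname{vol}}

\title[Finitary Isomorphism of Homogeneous Flows]{Finitary Isomorphism of Exponentially Mixing Homogeneous Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that exponentially mixing flows on compact homogeneous spaces are classified by entropy up to finitary isomorphism. In particular, the geodesic flows of any two closed oriented hyperbolic surfaces are conjugate by a homeomorphism between invariant sets of full measure. A part of the argument shows that ergodic automorphisms of compact nilmanifolds are finitarily Bernoulli. The proof plays exponential equidistribution of unstable leaves against polynomial growth in the central direction.
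\end{abstract}

\maketitle

\section{Introduction}

Ornstein \cite{O} proved that Bernoulli flows of equal entropy are isomorphic, and Ornstein and Weiss \cite{OW} showed that geodesic flows of closed hyperbolic surfaces are Bernoulli. The Bernoulli property is now known for large classes of homogeneous systems \cite{GS,Kan} and for exponentially mixing volume-preserving diffeomorphisms \cite{DKR}. The resulting isomorphisms are only measurable. In discrete time, Keane and Smorodinsky \cite{KS} found isomorphisms between Bernoulli shifts that are continuous in both directions outside null sets, and Rudolph \cite{R} extended this to Markov chains with exponential return times. Such statements are not formal consequences of Ornstein theory, several of whose main theorems fail in the finitary category \cite{Gab}. In continuous time, finitary isomorphisms have been constructed for Poisson, Markov and regenerative processes of infinite entropy \cite{Soo,Sp1}. As far as we know, the finitary form of Ornstein's theorem for flows of finite entropy has remained open even for geodesic flows of hyperbolic surfaces. We prove it for all exponentially mixing flows on compact homogeneous spaces.

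\subsection{Homogeneous flows}
Let $G$ be a nontrivial connected Lie group, $\Lambda$ a cocompact lattice, and $\mu$ the invariant probability measure on $X=G/\Lambda$. A \emph{homogeneous flow} has the form $T^t(x)=\exp(tY)x$. A map $T$, or a flow with time-one map $T$, is \emph{exponentially mixing} if for some $\kappa>0$ and all Lipschitz functions $f_0,f_1$,
$$
\int_X f_0\,(f_1\circ T^n)\,d\mu=\int_X f_0\,d\mu\int_X f_1\,d\mu+O\big(e^{-\kappa n}\|f_0\|_{Lip}\|f_1\|_{Lip}\big).
$$
A \emph{finitary isomorphism} between two measure-preserving actions on metrisable spaces is a measure-preserving homeomorphism between invariant sets of full measure that intertwines the actions. No change of time is allowed.

Our main result is the following.

\begin{theorem}\label{th:flow}
Two exponentially mixing homogeneous flows on compact homogeneous spaces are finitarily isomorphic if and only if they have the same entropy.
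\end{theorem}

The hypothesis holds when $G$ is a noncompact simple group with finite centre and $\operatorname{ad}Y$ has an eigenvalue with nonzero real part \cite{KM}. The two groups need not be related, and the spaces may have different dimensions. Taking $G=\mathrm{PSL}_2(\R)$ gives:

\begin{corollary}
The geodesic flows of any two closed oriented surfaces of curvature $-1$, with their normalised Liouville measures, are finitarily isomorphic.
\end{corollary}

The null sets cannot be dispensed with: a conjugacy that is a homeomorphism everywhere preserves the genus and the lengths of closed geodesics.

\subsection{Affine maps}
An \emph{affine map} of $X$ is the composition of a translation with a map induced by an automorphism of $G$ preserving $\Lambda$. The first half of the proof has the following by-product.

\begin{theorem}\label{th:map}
An exponentially mixing affine map of a compact homogeneous space is finitarily isomorphic to every Bernoulli shift of the same entropy.
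\end{theorem}

Gorodnik and Spatzier \cite[Th.~1.1]{GS} proved that all ergodic automorphisms of compact nilmanifolds are exponentially mixing, so the theorem applies to them.

\subsection{Method}
Our starting point is the mechanism of \cite{GS}: unstable leaves equidistribute at an exponential rate, and this rate absorbs polynomial growth along the central foliation. Section \ref{s:equi} puts it in the form of a counting estimate. In Section \ref{s:tower} we use the estimate to cut unstable leaves into nested tiles, all of which split in the same proportions. This gives a renewal process as a factor of the time-one map.

Two things are then missing. The renewal process need not determine the central coordinate of a point. We correct this in Section \ref{s:code} by rare relabellings. For a flow, moreover, the tiles depend on a choice of phase in $\R/\Z$. In Section \ref{s:flow} we let the phase jump in such a way that the orbit determines it.

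Several other ideas are borrowed. The thickening in Proposition \ref{p:count} is due to Margulis (see \cite{KM}). The tower resembles those of Young \cite{Y}, and the hierarchy of markers comes from \cite{KS}. State-dependent relabelling underlies road colouring \cite{AGW} and the work of Hoffman and Rudolph \cite{HR}. The folding in Section \ref{s:fold} is a relative of the Mineka coupling of random walks \cite{L}.

We use compactness of $X$ and constancy of the unstable Jacobian throughout. Noncompact quotients and variable curvature are not covered.

\section{Equidistribution of unstable leaves}\label{s:equi}

We treat flows and affine maps together. Let $\T$ be $\R$ or $\Z$ accordingly, let $T=T^1$ be exponentially mixing, and let $\alpha^t$, $t\in\T$, be the automorphisms of $G$ with $T^t(gx)=\alpha^t(g)T^t(x)$. Split the Lie algebra as $\fu\oplus\fc\oplus\fs$ according to whether the eigenvalues of $D\alpha$ have modulus $>1$, $=1$ or $<1$. Then $[\fc,\fu]\subset\fu$, and $\fu$ and $\fh=\fc\oplus\fs$ are subalgebras. We give the corresponding groups $U$ and $H$ right-invariant metrics such that for some $d\ge1$, $\lambda>1$ and all $t\ge0$,
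\begin{equation}\label{e:growth}
\|D\alpha^{\pm t}|_{\fc}\|\ll(1+t)^d,\qquad \|D\alpha^t|_{\fs}\|\ll\lambda^{-t},\qquad\|D\alpha^{-t}|_{\fu}\|\le\lambda^{-t}.
\end{equation}
Exponential mixing rules out polynomial growth of the whole derivative, so $\fu\ne0$. Since $T$ preserves $\mu$, also $\fs\neq0$. The entropy is $h=\log|\det D\alpha|_{\fu}|$.

The group $U$ is nilpotent, and it acts freely because $\alpha^{-t}$ contracts it. Its orbits are called \emph{leaves} and carry the distance $d_U(x,ux)=d(e,u)$. We write $U(\rho)$ and $U^\circ(\rho)$ for the closed and open balls about $e$.

\begin{lemma}\label{l:x0}
Some $x_0\in X$ lies outside the closure of $\{T^tx_0:t\ge1\}$.
\end{lemma}

\begin{proof}
Fix $r_1<1$ such that $(u,t)\mapsto T^t(ux)$ is injective on $U(r_1)\times([0,r_1]\cap\T)$ for all $x$. Choose a large $n$, and then a small closed ball $D\subset U$, such that $\alpha^n(D)$ lies in $U(r_1)$ and contains more than $n/r_1+1$ disjoint balls $Du_j$. If $O\subset X$ is a small enough open set, then by compactness each set $\bigcup_{s\le t\le s+r_1}T^tO$ with $0\le s\le n$ meets at most one of the sets $Du_jx$, whatever $x$ is. Hence $T^n(Dx)$ always contains a set $Dx'$ disjoint from $\bigcup_{0\le t\le n}T^tO$. Iterating, we find $y\in Dx$ whose forward orbit misses $O$. If $x$ has a dense backward orbit, so has $y$. Take for $x_0$ a point of that orbit in $O$.
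\end{proof}

Let $\Sigma\subset\Sigma^+$ be the images under $\xi\mapsto\exp(\xi)x_0$ of a small open cube centred at $0\in\fh$ and of its double. Put $q=\dim\Sigma$. Let $\cQ_n$ be the $n$-th dyadic partition of $\Sigma$ into cubes, and $\partial\cQ_n$ the union of their boundaries. Balls $B(c,\e)\subset\Sigma^+$ refer to the metric of $H$. We write $c'\ominus c$ for the small vector $\xi\in\fh$ with $c'=\exp(\xi)c$.

Fix $r>0$ and put $R=3r(\lambda+1)/(\lambda-1)$. We take $R$ and $\Sigma^+$ much smaller than the injectivity radius, so that $(u,c)\mapsto uc$ embeds $U(100R)\times\Sigma^+$ in $X$, and the closure $\mathcal B$ of the image contains no $T^tx_0$ with $t\ge1$. In these coordinates $\mu=\vol\times m$, where $\vol$ is a Haar measure on $U$ and $m$ is smooth. We normalise $m(\Sigma)=1$. Density of the backward $T$-orbit is a property of leaves, so it holds for $m$-almost every $c$.

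\begin{prop}\label{p:count}
There is $\kappa>0$ such that for all $x\in X$, $t\ge0$, and Lipschitz functions $\phi$, $\psi$ compactly supported in $U(20R)$ and $\Sigma^+$,
$$
e^{-ht}\sum_{(u,c):\,T^{-t}c=ux}\phi(u)\psi(c)=\int\phi\,d\vol\int\psi\,dm+O\big(e^{-\kappa t}\|\phi\|_{Lip}\|\psi\|_{Lip}\big).
$$
Moreover, uniformly over $\rho\le10R$ and cubes $E\subset\Sigma$,
\begin{equation}\label{e:count}
e^{-ht}\,\#\{c\in E:\ d_U(x,T^{-t}c)\le\rho\}=\vol(U(\rho))\,m(E)+O(e^{-\kappa t}).
\end{equation}
\end{prop}

\begin{proof}
Let $\chi$ be a bump function of integral one on the $\e$-ball of $H$. Apply mixing to the function $gux\mapsto\chi(g)\phi(u)$ and to a Lipschitz function $f$. The measure $\mu$ is a product in the coordinates $(g,u)$, and $T^t(gux)$ is within $O((1+t)^d\e)$ of $T^t(ux)$. Taking for $\e$ a small power of $e^{-t}$, we obtain
$$
\int\phi(u)f(T^t(ux))\,d\vol(u)=\int\phi\,d\vol\int f\,d\mu+O\big(e^{-\kappa t}\|\phi\|_{Lip}\|f\|_{Lip}\big).
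$$
Now let $f(vc)=\chi'(v)\psi(c)$, where $\chi'$ is a fixed bump function of integral one on $U(R)$. The left side splits into $O(e^{ht})$ terms, one for each pair $(u,c)$, equal to $e^{-ht}\psi(c)(\phi(u)+O(\lambda^{-t}\|\phi\|_{Lip}))$. This proves the first claim. The second follows, with a smaller $\kappa$, by approximating indicator functions from above and below.
\end{proof}

A \emph{branch of duration $t$} on a connected subset of $\Sigma^+$ is a map to $\Sigma^+$ of the form $f(c)=T^t(u_f(c)c)$, where $u_f$ is continuous with values in $U(3R)$.

\begin{lemma}\label{l:branch}
Let $c,c'\in\overline\Sigma$ and $d_U(c,T^{-t}c')\le2R$. On a ball of radius $\gg(1+t)^{-d}$ about $c$ there is a unique branch of duration $t$ with $f(c)=c'$. It satisfies
$$
f(\exp(\xi)c)=\exp(D\alpha^t\zeta)c',\qquad|\zeta|\ll|\xi|,\qquad\zeta_{\fc}=\xi_{\fc}+O(|\xi_{\fs}|+|\xi|^2).
$$
Every branch is an injective local diffeomorphism that multiplies $m$ by $e^{-ht}$, and $u_f$ has uniformly bounded derivative. For a flow, branches commute with $T^\sigma$ for small $\sigma$.
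\end{lemma}

\begin{proof}
Write $T^{-t}c'=uc$ and solve $u'\exp(\xi)=\exp(\zeta)u$ for $u'\in U$ and $\zeta\in\fh$. This defines $f$, and transversality of $\Sigma^+$ to the leaves gives uniqueness. Up to $O(|\xi|^2)$, the vector $\zeta$ equals $\operatorname{Ad}(u)\xi$ modulo $\fu$, and $\operatorname{Ad}(u)$ is the identity on $\fc$ modulo $\fu$. The factor $e^{-ht}$ appears because $T^t$ preserves $\vol\times m$ and multiplies $\vol$ by $e^{ht}$. The last claim holds because the flow preserves the family of leaves.
\end{proof}

The discontinuities of the maps that we construct will lie in the sets
$$
\cW_n=\{c\in\Sigma^+:\ d_U(c,T^{-t}\partial\cQ_n)\le10R\text{ for some }t\in\T\cap2^{-n}\Z\cap[0,n]\}.
$$

\begin{lemma}\label{l:wall}
There is $C_1>1$ such that for $n\geq1$ the $\e$-neighbourhood of $\cW_n$ has $m$-measure at most $C_1^n\e$.
\end{lemma}

\begin{proof}
The union of the relevant sets $U(11R)T^{-t}\partial\cQ_n$ is covered by $e^{O(n)}$ images of a cube of dimension $\dim X-1$ under $e^{O(n)}$-Lipschitz maps. Its $O(\e)$-neighbourhood therefore has $\mu$-measure at most $e^{O(n)}\e$. It contains $U(R)c$ for every $c$ within $\e$ of $\cW_n$.
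\end{proof}

\section{The renewal tower}\label{s:tower}

\subsection{Construction}
We may assume that $\kappa\le\min(h,\log\lambda)$. Given $\gamma>0$ and $n_0$, put $N_n=0$ for $n<n_0$, and define recursively
\begin{equation}\label{e:N}
N_n=\lfloor\gamma b_ne^{hn}\rfloor\ \ (n\ge n_0),\qquad P_n=N_ne^{-hn},\qquad b_n=1-\sum_{j<n}P_j.
\end{equation}
If $\gamma$ is small and $n_0$ is large, then
\begin{equation}\label{e:b}
b_{n-j}\le e^{\kappa j/2}b_n\ \ (j\ge0),\qquad\gamma b_n/2\le P_n\le\gamma b_n\ \ (n\ge n_0).
\end{equation}
Thus $(P_n)$ is an aperiodic distribution with an exponential tail. Let $\bar\tau$ be its mean.

Let $I$ be an alphabet with $N_n$ letters of \emph{duration} $\tau(i)=n$, and give $i$ the probability $p(i)=e^{-h\tau(i)}$. Durations of words add and probabilities multiply. By Kendall's renewal theorem \cite[Ch.~15]{MT}, for some $\kappa'>0$,
\begin{equation}\label{e:renewal}
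\sum_{\tau(w)=n}p(w)=1/\bar\tau+O(e^{-\kappa'n}).
\end{equation}

We define maps $F_i:\Sigma\to\Sigma$ by induction on the duration. Let $O_n$ be the set of points of $\Sigma$ not in the image of any $F_i$ with $\tau(i)<n$. For $Q\in\cQ_n$ with centre $c_Q$, list the branches $f$ of duration $n$ on $\overline Q$ with $u_f(c_Q)\in U(2r)$, in order of increasing $d(e,u_f(c_Q))$. For $c\in Q$, take the first $N_n$ branches in the list with $f(c)\in O_n$. Their values are the points $F_i(c)$ with $\tau(i)=n$.

We call $c$ the \emph{parent} of $F_i(c)$. For large $n_0$ we have $d_U(c,T^{-n}F_i(c))\le3r$. Hence a point $F_i(c)$ determines both $i$ and $c$, so that \emph{ancestry is unique}. For a word $w$ let $F_w$ be the composition, with the first letter applied first. Summing a geometric series gives $d_U(c,T^{-\tau(w)}F_w(c))\le R$.

We must check that there are enough branches. Let $o_n(c,\rho)$ be the number of $c'\in O_n$ with $d_U(c,T^{-n}c')\le\rho$.

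\begin{lemma}\label{l:orphan}
Suppose that the maps of duration less than $n$ are defined. For $\rho\le r$ and $j_0\ge0$,
$$
e^{-hn}o_n(c,\rho)\le\vol(U(\rho))\,b_{n-j_0}+O\big((\gamma e^{-\kappa j_0/2}+e^{-\kappa n/2})b_n\big),
$$
with equality when $j_0=0$. The implied constant does not depend on $\gamma$ or $n_0$.
\end{lemma}

\begin{proof}
Let $Z_j(\rho)$ be the number counted in \eqref{e:count} for $x=c$, $t=j$, $E=\Sigma$. A point of $\Sigma\setminus O_n$ is uniquely of the form $c'=F_i(c'')$ with $\tau(i)=n-j$, $j\ge1$, and then $d_U(T^{-j}c'',T^{-n}c')\le3r\lambda^{-j}$. Each $c''$ has exactly $N_{n-j}$ such children. Hence
$$
Z_n(\rho)-\sum_{j\ge1}N_{n-j}Z_j(\rho+3r\lambda^{-j})\le o_n(c,\rho)\le Z_n(\rho)-\sum_{j>j_0}N_{n-j}Z_j(\rho-3r\lambda^{-j}).
$$
By \eqref{e:count}, $e^{-hj}Z_j(\rho\pm3r\lambda^{-j})=\vol(U(\rho))+O(e^{-\kappa j})$. Now use \eqref{e:b}.
\end{proof}

For all sufficiently small $\gamma$ and then all sufficiently large $n_0$, the lemma gives $o_n(c,r)\ge N_n$. By Lemma \ref{l:branch}, the points counted are values of branches in the list. So the induction goes through. Since $m(O_n)=b_n\to0$, almost every point has an infinite line of ancestors.

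\begin{lemma}\label{l:local}
Let $c\in\Sigma\setminus\cW_n$, $t\in\T\cap2^{-n}\Z\cap[0,n]$, and $c'\in\overline\Sigma$ with $d_U(c,T^{-t}c')\le5R$. Then $c'\notin\partial\cQ_n$, and each $F_i$ with $t+\tau(i)\le n$ is a branch near $c'$.
\end{lemma}

In other words, when $c$ moves slightly, these points $c'$ move along branches and keep their cubes and their family relations.

\begin{proof}
Put $Y_n=\bigcup_{j=0}^nT^{-j}\partial\cQ_n$. It suffices to show that the maps of duration $n$ are branches near every $c\in\Sigma$ with $d_U(c,Y_n)>R$. We prove at the same time that the indicator of $O_n$ is constant near every $c'\in\Sigma^+$ with $d_U(T^{-n}c',Y_n)>R-3r$.

The second statement holds for $O_{n_0}=\Sigma$. If it holds for $n$, then so does the first, because near $c$ neither the list nor the conditions $f(c)\in O_n$ change. Next let $d_U(T^{-n}c',Y_n)>R+3r$. If $c'$ is a limit of points $F_i(c_l)$ with $\tau(i)=n$, then the $c_l$ converge to a point near which these maps are branches, and their images cover a neighbourhood of $c'$. So the indicator of $O_{n+1}$ is constant near $c'$. Since $(R+3r)/\lambda=R-3r$ and $T^{-1}Y_n\subset Y_{n+1}$, the second statement holds for $n+1$.
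\end{proof}

\subsection{Tiles}
The priority given to nearby points lets us recognise some ancestors without knowing the past.

\begin{lemma}\label{l:cert}
There are $\rho_0>0$ and an open cube $\Sigma_0\subset\Sigma$ such that if $c\in\Sigma_0$, $c'\in\Sigma$, $n\geq0$ and $T^{-n}c'\in U^\circ(\rho_0)c$, then $c'=F_w(c)$ for a word $w$ of duration $n$.
\end{lemma}

\begin{proof}
In Lemma \ref{l:orphan} choose $j_0$ large, then $\rho$ small, then $j_1$ large. We get $o_j(c,\rho)\le N_j$ for $j>j_1$. By the ordering of the lists, every $c''\in O_j$ with $j>j_1$ and $d_U(c,T^{-j}c'')\le\rho/2$ is then a child of $c$ of duration $j$. We also require $R\lambda^{-j_1}\le\rho/4$. Choose $\rho_0\le\rho/4$ and $\Sigma_0\ni x_0$ so small that
$$
B_0=U^\circ(\rho_0)\Sigma_0
$$
satisfies $T^jB_0\cap\mathcal B=\emptyset$ for $1\le j\le j_1$.

Let $n\ge1$. Place $c'$ at time $n$, and pass to parents for as long as they exist and the time stays positive. We arrive at a point $c''\in O_j$ at a time $j\ge1$. The point $x=T^{-n}c'\in B_0$ satisfies $T^jx\in U(R)c''$. Hence $j>j_1$ and $d_U(c,T^{-j}c'')\le\rho/2$, so $c''$ is a child of $c$.
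\end{proof}

\begin{lemma}\label{l:reach}
\begin{enumerate}
\item[(i)] Let $Q\subset\Sigma_0$ be a cube. For all large $n$ and all $c\in\Sigma$ there is a word $w$ of duration $n$ with $F_w(c)\in Q$.
\item[(ii)] For every nonempty open $O\subset X$ there are a dyadic cube $Q(O)\subset\Sigma_0$, a neighbourhood $\mathcal N$ of $U(2R)\overline{Q(O)}$ and a number $L(O)$ such that every coset of $\Z$ in $\T$ contains some $t\in[1,L(O)]$ with $T^{-t}\mathcal N\subset O$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Almost all backward orbits are dense. So there are $j_2$ and a finite union $E$ of dyadic cubes with $\vol(U(R))\,m(\Sigma\setminus E)<1/(2\bar\tau)$, such that every point of $E$ enters $B_0$ within $j_2$ backward steps. By \eqref{e:count} and \eqref{e:renewal}, every $c$ has a descendant in $E$ at a fixed large time. By Lemma \ref{l:cert} and uniqueness of ancestry, $c$ has a descendant $c''\in\Sigma_0$ at a bounded time. Finally, \eqref{e:count} and Lemma \ref{l:cert} give descendants of $c''$ in $Q$ at all large times.

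(ii) Take $c\in\Sigma_0$ with a dense backward $T$-orbit. Every coset contains some $t\ge2$ with $T^{-t}(U(2R)c)\subset O$. This inclusion is an open condition, and $\T/\Z$ is compact.
\end{proof}

By (i), if we start from any $c$ and apply independent letters, then the time needed to reach $Q$ has an exponential tail, uniformly in $c$.

Define the \emph{tile} of $c$ by
$$
S(c)=\bigcup_{w:\,F_w(c)\in\Sigma_0}T^{-\tau(w)}\big(U^\circ(\rho_0)F_w(c)\big).
$$
A \emph{node} is a pair $(t,c)\in\T\times\Sigma$. Its \emph{state} is $c$, its \emph{phase} is $t$ modulo $1$, and its tile is $T^{-t}S(c)$.

\begin{prop}\label{p:tile}
For every $c\in\Sigma$, the set $S(c)$ is open in its leaf, lies in $U(R)c$, and has volume $1/\bar\tau$. It contains the tiles of the nodes $(\tau(w),F_w(c))$. If the tiles of two distinct nodes of the same phase meet, then one node is an ancestor of the other.
\end{prop}

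\begin{proof}
By Proposition \ref{p:count}, the sets $T^{-n}\Sigma$ equidistribute in every leaf, with density $e^{hn}$. By Lemma \ref{l:cert}, if $T^{-n}c'$ lies in a given compact subset of $S(c)$ and $n$ is large, then $c'$ descends from $c$. Consequently $S(c)\subset U(R)c$, and $\vol S(c)\le1/\bar\tau$ by \eqref{e:renewal}. Also, nodes of the same phase whose tiles meet have a common descendant, which proves the last claim.

Suppose that $F_w(c)\in Q(B_0)$ and $\tau(w)\ge L(B_0)$. By Lemmas \ref{l:reach}(ii) and \ref{l:cert}, the compact set $T^{-\tau(w)}(U(R)F_w(c))$ lies in $S(c)$. Choose finitely many such words so that a random sequence begins with one of them with probability at least $1-\e$. Counting their extensions by \eqref{e:renewal}, we see that the union of the compact sets has volume at least $(1-\e)/\bar\tau$.
\end{proof}

\section{From a factor to an isomorphism}\label{s:code}

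\subsection{Codings}
A \emph{coding} consists of a countably infinite alphabet $A$, durations $\tau(i)\in\T\cap[1,\infty)$, and Borel maps $F_i:\Sigma\to\Sigma$. We require that the numbers $p(i)=e^{-h\tau(i)}$ sum to one, and that for every $c$ the sets $T^{-\tau(i)}S(F_i(c))$ be disjoint subsets of $S(c)$.

A \emph{chain over $x$} is a sequence of nodes $(t_l,c_l)$ whose tiles contain $x$, together with letters $i_l$, such that $t_{l+1}=t_l+\tau(i_l)$ and $c_{l+1}=F_{i_l}(c_l)$. A node and $x$ determine the continuation of a chain. If $x$ is uniformly distributed in the first tile, then the letters are independent with law $p$.

A word $w$ is \emph{$\e$-regular at $c$} if $B(c,\e)\subset\Sigma$ and $F_w$ is a branch on this ball. We call a coding
\begin{itemize}
\item \emph{$C_0$-tame} if, for every integer $n$, the letters of duration $>n$ have total probability at most $C_0e^{-n/C_0}$, while the other letters have durations in $2^{-n}\Z$ and are branches near every point of $\Sigma\setminus\cW_n$;
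\item \emph{faithful} if every $x$ in an invariant set of full measure has a unique two-sided chain, each letter of this chain is $\e$-regular at its state for some $\e>0$, and the chain depends continuously on $x$ in this set;
\item \emph{$\delta$-transitive on $\Sigma_*\subset\Sigma$} if there is $n_*$ such that, for all $c\in\Sigma$ and $\hat c\in\Sigma_*$, some word of duration $n_*$ maps $c$ into $B(\hat c,\delta/2)$.
\end{itemize}

The \emph{renewal model} $Y_A$ is the space of tilings of $\T$ by intervals labelled by letters and having the corresponding lengths. It carries the translation action and the stationary measure for which successive letters are independent with law $p$. Two tilings are close if they agree on a long interval after a small translation. For chains we ask in addition that the states be close.

\begin{prop}\label{p:iso}
Given $C_0$ and $\sigma>0$, there is $\delta_1>0$ with the following property. If a coding $A$ is $C_0$-tame, faithful, and $\delta_1$-transitive on a set $\Sigma_*$ with $m(\Sigma_*)\ge\sigma$, then $X$ is finitarily isomorphic to $Y_A$.
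\end{prop}

In the proof, implied constants depend on $A$ only through $C_0$. We begin with two facts.

First, given the chain of a $\mu$-random point up to its first node after a fixed time, the later letters are independent with law $p$. Indeed, by uniqueness, the points with this past form the tile of that node. The conditional measures of $\mu$ along leaves are multiples of $\vol$.

The second fact is that discontinuities are rarely approached.

\begin{lemma}\label{l:cut}
There is $a=a(C_0)\in(0,10^{-4}/d)$ with the following property. Start from an $m$-random state and apply at most $\e^{-2a}$ independent letters. For any Borel set $E$, with probability $1-O(\e^a+\e^{-1/4}m(E))$, every letter is $\e^{0.9}$-regular at its state and no state lies in $E$.
\end{lemma}

\begin{proof}
Realise the process as a chain over a point distributed according to $\bar\tau\mu$ on $\bigcup_cS(c)$. By invariance of $\mu$, for each fixed $t$ the probability of a node in $\{t\}\times E$ is at most $m(E)$. Let $D=\e^{-2a}$, and let $n$ be maximal with $(2C_1)^n\le\e^{-1/8}$. Outside an event of probability $DC_0e^{-n/C_0}$, all durations are at most $n$, and all times lie in $2^{-n}\Z\cap[0,Dn]$. By Lemma \ref{l:wall}, the remaining probability of failure is $O(Dn2^n(C_1^n\e^{0.9}+m(E)))$. Now take $a$ small.
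\end{proof}

\subsection{Blocks}
Put $a'=a/64$, $\beta=a'/20$ and $\delta_{i+1}=\delta_i^{3/2}$. Let $g_i$ be the least integer with $e^{-\kappa g_i/q}\le\delta_i^2$.

Choose $N_*=N_*(C_0)$ so large that, for small $\delta_1$, a word of $g_i$ letters uses only durations $\le N_*$ with probability at least $\delta_i^{\beta/2}$. Such words have only $O(g_i)$ different durations. Hence some set $\mathcal V_i$ of them, all of the same duration, has probability at least $\delta_i^\beta$. In this section, a letter of $A$ is \emph{short} if its duration is at most $\max(N_*,n_*)$.

We shall choose distinct letters $\mathsf t_1,\mathsf t_2,\ldots$ that are not short, and numbers $\e_k\in\{\delta_2,\delta_3,\ldots\}$, with
\begin{equation}\label{e:trigger}
\e_k^{a/2}\le p(\mathsf t_k)\le\e_k^{a/4}.
\end{equation}
Since $A$ is infinite, $\e_k$ can be taken as small as we wish in terms of all earlier choices. Put $A_0=A$ and $\e_0=1$.

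A \emph{block of rank $k$} is a word over $A_{k-1}$ made of the following pieces:
\begin{itemize}
\item the letter $\mathsf t_k$;
\item an \emph{opening round}, which is a word of duration at least $n_*$ whose proper prefixes have duration less than $n_*$;
\item a \emph{stage} $i$ for each $i$ with $\delta_i>\e_k$, in increasing order, consisting of $1+\lceil\delta_i^{-6\beta}\rceil$ \emph{rounds} of $g_i$ letters each.
\end{itemize}
The alphabet $A_k$ is obtained from $A_{k-1}$ by replacing $\mathsf t_k$ with all the blocks. It is a complete prefix code. A block has at most $\e_k^{-7\beta}$ letters, and we require $p(\mathsf t_k)\e_k^{-7\beta}\le2^{-k-1}$. The mean duration in $A_k$ is then at most twice that in $A$.

For a block $b$ we shall set $F_b(c)=F_{\pi_c(b)}(c)$. Here $\pi_c$ is a permutation of the blocks, and the right side is a composition over $A_{k-1}$. We call $b$ the \emph{label} and $\pi_c(b)$ the \emph{true word}. The permutations, constructed in Section \ref{s:fold}, obey three rules.
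\begin{enumerate}
\item[(R1)] The rounds are treated in order. Each is changed by an involution that preserves duration and moves only words of short letters. The involution depends on the earlier rounds of the label and on the current state.
\item[(R2)] The state enters only through a finite partition of $\Sigma$. The states whose $\e$-ball meets two atoms have measure $O(\e_k^{-2}\e)$. For almost every $x$, all states of its chain are interior points of atoms.
\item[(R3)] A round of stage $i$ is moved only if it begins within time $n_*+\delta_i^{-a}$ of the end of $\mathsf t_k$.
\end{enumerate}

Call a word \emph{$\e$-good at $c$} if its duration is at most $\e^{-2a}$ and each of its subwords is $\e$-regular at the state where that subword begins.

\begin{lemma}\label{l:good}
Take an $m$-random state and $l$ independent letters of $A_k$.
\begin{enumerate}
\item[(i)] If $\e\le\e_k^8$ and $l\le\e^{-a}$, the word is $\e$-good with probability $1-O(\e^a)$.
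\item[(ii)] If $l\le\e^{-a'}$, the word is $\e$-good with probability $1-O(\e^{a'})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Markov's inequality bounds the duration. Passing to true words at all ranks is a bijection that preserves probabilities, so the true letters of $A$ are independent. Apply Lemma \ref{l:cut}, taking for $E$ the states whose $\e^{0.9}$-ball meets two atoms of a partition of rank at most $k$. Here $m(E)\ll\e^{0.65}$. By Lemma \ref{l:branch}, two states at distance $\e$ stay within $\e^{0.9}$ for time $\e^{-2a}$, as long as they follow the same branches. By induction along the word they make the same decisions, and so they do follow the same branches.

(ii) Let $j\le k$ be maximal with $\e\le\e_j^8$. By \eqref{e:trigger}, a block of rank greater than $j$ occurs with probability $O(l\e^{a/32})=O(\e^{a'})$. Otherwise we have a word over $A_j$, to which (i) applies.
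\end{proof}

\subsection{Folding the central direction}\label{s:fold}
Exponential equidistribution enters again through the following lemma.

\begin{lemma}\label{l:pair}
There is $C$ with the following property. Let $\mathcal V$ be a set of words over $A$ of duration $t$ and total probability $P$. Let $c\in\Sigma$, $\rho\ge e^{-\kappa t/q}$, $M\ge C/P$, and $v\in\fc$ with $C\rho\le|v|\le1/(CM)$. Then $\mathcal V$ contains disjoint pairs $(w,w')$, of total probability at least $P/2$, each satisfying
$$
F_{w'}(c)\ominus F_w(c)=jv+O(\rho)\quad\text{for some integer }1\le j\le M.
$$
\end{lemma}

\begin{proof}
Take a maximal family of such pairs, and suppose that the remaining words have probability at least $P/2$. Their endpoints are distinct, since their tiles are disjoint. By \eqref{e:count}, a ball of radius $\rho$ contains $O(e^{ht}\rho^q)$ endpoints. Hence the union $E$ of the $\rho$-balls about the endpoints has measure $\gg P$. The sets $\exp(jv)E$, $0\le j\le M$, lie in $\Sigma^+$ and have comparable measures, so two of them meet. This yields one more pair, and its words are distinct because $|v|\ge C\rho$.
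\end{proof}

We now define the involutions for the stages. Fix a \emph{reference state} $\hat c$ at the start of stage $1$, and let it evolve by the rounds of the label, unchanged. The aim of stage $i$ is to bring every state within $\delta=\delta_i$ of the reference to within $\delta^{3/2}$ of it.

The first round of the stage is left unchanged. Let $t$ denote the time elapsed since its end, and give the current state $c$ the coordinate
$$
y(c)=D\alpha^{-t}(c\ominus\hat c)_{\fc}.
$$
Fix a basis $(e_j)$ of $\fc$. We maintain a box in $\fc$ that contains $0$ and depends only on the label. Initially all its sides are $[-\delta^{0.99},\delta^{0.99}]$.

At the start of a later round, let $s$ be the length of a longest side, say the $j$-th. If $s\le\delta^{1.7}$, or if $\fc=0$, the round is left unchanged. Otherwise let $n$ be the duration of the words in $\mathcal V_i$. Apply Lemma \ref{l:pair} to those which are $\delta^{1/2}$-regular at $\hat c$, with
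$$
\rho=\delta^2,\qquad M=\lceil\delta^{-2\beta}\rceil,\qquad v=\frac{s}{2M}D\alpha^{t+n}e_j.
$$
Each pair then satisfies
\begin{equation}\label{e:nudge}
F_{w'}(\hat c)\ominus F_w(\hat c)=s'D\alpha^{t+n}e_j+O(\delta^2),\qquad s/(2M)\le s'\le s/2.
\end{equation}

Cut the $j$-th side at its midpoint, and choose a closed half containing $0$. States on that side of the midpoint use the label unchanged. States on the other side exchange $w$ and $w'$ in every pair. The side of a state is decided by the centre of its cell in a fixed grid of mesh $\e_k^2$.

If the label is $w$ or $w'$, translate the other half of the box by $s'e_j$ or $-s'e_j$ respectively. The new box is the convex hull of the two halves, and its $j$-th side has length $s\pm s'$. The two signs are equally likely, since $p(w)=p(w')$. Unpaired labels leave the box as it is.

We declare \emph{failure}, and leave all later rounds unchanged, as soon as one of the following occurs:
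\begin{enumerate}
\item[(F1)] the label read since the start of stage $1$ is not $\delta^{1/2}$-good at the initial reference state;
\item[(F2)] the words of $\mathcal V_i$ that are $\delta^{1/2}$-regular at the current reference state have probability less than $\delta^\beta/2$;
\item[(F3)] the sum of the sides exceeds $\delta^{0.98}$;
\item[(F4)] the stage ends with a side longer than $\delta^{1.7}$.
\end{enumerate}
Before failure all relevant times are $O(\delta^{-a})$. Thus the polynomial factors in \eqref{e:growth} are $O(\delta^{-0.001})$, and the hypotheses of Lemma \ref{l:pair} hold.

\begin{lemma}\label{l:fold}
Let $\delta_1$ be small. If the initial reference state is $m$-random and the label is independent of it, failure has probability $O(\delta_1^\beta)$. If there is no failure, the stages map the $\delta_1$-ball about the initial reference into the $\e_k$-ball about the final one.
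\end{lemma}

\begin{proof}
Consider stage $i$. At most $\delta^{-7\beta}$ letters are read up to its end, so (F1) has probability $O(\delta^{10\beta})$ by Lemma \ref{l:good}(ii). When (F2) occurs, the next round is irregular with conditional probability at least $\delta^\beta/2$. Hence (F2) has probability $O(\delta^{9\beta})$. The sum of the sides is a nonnegative martingale, so (F3) has probability $O(\delta^{0.01})$.

For (F4), let $\Psi$ be the sum of the square roots of the sides. Since
$$
\tfrac12\big(\sqrt{s+s'}+\sqrt{s-s'}\big)\le\sqrt s\,\big(1-1/(32M^2)\big),
$$
every round in which pairs are formed reduces the conditional expectation of $\Psi$ by a proportion $\gg\delta^{5\beta}$. There are at least $\delta^{-6\beta}$ rounds, so (F4) has probability $O(\delta)$. Summing over $i$ proves the first claim.

Now suppose that there is no failure, and start stage $i$ with a state within $\delta$ of the reference. Write $\xi=c\ominus\hat c$. Every round has duration at least $g_i$, and so contracts $\fs$ by a factor $O(\delta^2)$. After the first round, $y(c)$ is in the box and $|\xi_{\fs}|\le\delta^{1.9}$.

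We claim that the bound on $\xi_{\fs}$ persists, and that each round increases the distance from $y(c)$ to the box by at most $\delta^{1.88}$. As long as this is so, $|\xi|\le\delta^{0.96}$. Lemma \ref{l:branch}, formula \eqref{e:nudge} and the Campbell--Hausdorff formula show that the new $\xi_{\fs}$ is $O(\delta^{1.92})$. They also show that $y(c)$ changes by $O(\delta^{1.89})$, apart from the term $\pm s'e_j$ when an exchange is made. Translating the half-space beyond the midpoint does not increase the distance to the box, in the maximum norm, when the box is updated. Deciding the side from the grid costs $O(\delta^{1.99})$. This proves the claim.

The accumulated error is less than $\delta^{1.8}$, and the final box contains $0$ and has sides at most $\delta^{1.7}$. So the stage ends with $|\xi|\le\delta^{1.6}$, and the state is within $\delta_{i+1}$ of the reference.
\end{proof}

Let $l_k=\lfloor1/(2p(\mathsf t_k))\rfloor$, and follow the stages by $l_k$ further letters of $A_{k-1}$. By Lemma \ref{l:good}(i), the whole word is $2\e_k$-good with probability $1-O(\e_k^a)$. We fix $\delta_1$ so that failure has probability at most $\sigma/20$. Then there is $\hat c\in\Sigma_*$ for which, with probability at least $9/10$, there is no failure and the word is $2\e_k$-good. This $\hat c$ is the reference state of rank $k$.

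It remains to define the opening round. Fix a word $w_*$ of duration $n_*$ and a radius $\delta'\in[\delta_1/2,\delta_1]$. At the state $c$, exchange $w_*$ with the first word of duration $n_*$ that maps $c$ into $B(\hat c,\delta')$. If the label of the opening round is not $w_*$, we leave all stages unchanged.

Rules (R1) and (R3) hold by construction. The estimate in (R2) follows from Lemmas \ref{l:branch} and \ref{l:wall}, since $\e_k$ is small in terms of $n_*$. By faithfulness, every word is a branch near almost every state of the stationary chain, because every word has positive probability. We choose $\delta'$ and the position of the grid so that these states almost surely avoid the sphere and the boundaries of the cells. Then (R2) holds in full.

Call a word over $A_k$ \emph{decisive} if it consists of a block of rank $k$ with opening round $w_*$ and no failure, followed by $l_k$ letters of $A_{k-1}\setminus\{\mathsf t_k\}$, and if it satisfies the goodness condition above. Decisive words have total probability at least
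\begin{equation}\label{e:decisive}
\tfrac25\,e^{-hn_*}p(\mathsf t_k).
\end{equation}
The block of a decisive word maps \emph{all} of $\Sigma$ into a ball of radius $\e_k$, and on this ball the remaining letters act as a single branch.

\subsection{Proof of Proposition \ref{p:iso}}
Let $Z_0(x)\in Y_A$ be the tiling given by the chain of $x$. Suppose that $Z_{k-1}(x)$ is a tiling by letters of $A_{k-1}$ with the renewal law. Call an endpoint \emph{free} if $\mathsf t_k$ is not among the preceding $\e_k^{-7\beta}$ letters. No block can contain a free endpoint in its interior, and almost surely free endpoints occur arbitrarily far in the past. So the letters can be grouped into letters of $A_k$ in exactly one way, and this grouping is continuous.

Replace each new block $b$ by $\pi_c^{-1}(b)$, where $c$ is the state of the chain at its start. This defines $Z_k(x)$. The states at its endpoints evolve by the maps of $A_k$. By (R2), $Z_k$ is continuous on an invariant set of full measure. Its endpoints are stopping times for the chain, and each $\pi_c$ preserves probabilities. So its future letters are independent, and by stationarity and the ergodic theorem $Z_k$ has the renewal law. Spelling out the blocks, we also regard $Z_k$ as a map to $Y_A$. It is measure-preserving, and the grouping can be recovered continuously from free endpoints.

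Letters of $A$ that are not short are never changed or displaced. Suppose that the time $s$ lies in a maximal run of short letters of duration $g$. A round of stage $i$ covering $s$ can be moved only if $g_i\le g$. By (R3), step $k$ can therefore affect $s$ only if $\mathsf t_k$ ends within a distance of $s$ that depends on $g$ but not on $k$.

Thus, for each bounded interval, finitely many of the unchanged letters specify a finite set of steps that can affect the interval. It follows that $Z=\lim Z_k$ exists, is equivariant and measure-preserving, and is continuous on an invariant set $X_0$ of full measure.

Let $E_k$ be the event that $0$ lies in the middle half of the interval occupied by the last $l_k$ letters of a decisive word of $Z_k(x)$. These intervals are disjoint and have length at least $l_k$. By \eqref{e:decisive} and the bound on mean durations, $\inf_k\mu(E_k)>0$.

For $x\in E_k$, a bounded part of $Z_k(x)\in Y_A$ certifies the decisive word together with its grouping. We choose the later letters $\mathsf t_j$ so rare that, on a subset $E_k'$ of at least half the measure, the unchanged letters also certify that no step $j>k$ affects this part.

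Let $x\in E'_k$, and let $\tilde x\in X_0$ have $Z(\tilde x)$ sufficiently close to $Z(x)$. After an arbitrarily small shift of $\tilde x$ in time, $Z_k(x)$ and $Z_k(\tilde x)$ contain the same decisive word at the same place. Let its last $l_k$ letters occupy $[s,s']$. The two states at time $s$ lie in one $\e_k$-ball and then follow one branch. If $c',\tilde c'$ are the states at time $s'$, Lemma \ref{l:branch} shows that $T^{-s'}c'$ and $T^{-s'}\tilde c'$ are within $O(|s|^d\e_k)$. Hence
$$
d(x,\tilde x)\ll\e_k^{1-2ad}+\lambda^{-l_k/4}.
$$

So if $x\in\limsup E'_k$, then $Z(\tilde x)\to Z(x)$ implies $\tilde x\to x$. This property of $x$ is invariant, and by ergodicity it holds on an invariant set of full measure. On that set $Z$ is a homeomorphism onto its image. \qed

\subsection{Proof of Theorem \ref{th:map}}
Let $\T=\Z$. By Proposition \ref{p:tile} and Lemma \ref{l:local}, $I$ is a tame coding. By Lemma \ref{l:reach}(i), it is $\delta$-transitive on $\Sigma_0$ for every $\delta$.

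Almost every orbit visits $B_0$ at arbitrarily large times, at points $uc$ such that $c$ has infinitely many ancestors and none of them lies in a set $\cW_n$. By Proposition \ref{p:tile}, these nodes and their ancestors form the unique chain. Nearby points visit $B_0$ at the same times, and their recent ancestors are obtained by inverting the same branches. So $I$ is faithful, and $X$ is finitarily isomorphic to $Y_I$.

Record at each integer the current letter and the position in it. This presents $Y_I$ as a mixing countable-state Markov chain with exponential return times, of entropy $\sum p(i)h\tau(i)/\bar\tau=h$. By Rudolph's theorem \cite{R} (see also \cite[Th.~1.1]{Sp2}), such a chain is finitarily isomorphic to a Bernoulli shift. Bernoulli shifts of equal entropy on finite or countable alphabets are finitarily isomorphic \cite{KS,MS}. \qed

\section{Flows}\label{s:flow}

In this section $\T=\R$, and we prove Theorem \ref{th:flow}. The coding $I$ is no longer faithful, since there is a chain for each phase. We replace it by a coding in which the phase sometimes changes.

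\subsection{Changing the phase}

\begin{lemma}\label{l:switch}
There are $n_0'$, a nonempty open set $B_1\subset B_0$, and codings $I_\varphi$, $\varphi\in[0,1)$, with durations in $\varphi+\Z$ and uniformly exponential tails, such that the following holds. If a letter of $I_\varphi$ starts at time $0$ in a chain over $x$, and $T^tx\in B_1$ for some $t\in\varphi+\Z$ with $t\ge n_0'$, then its duration is at most $t$.
\end{lemma}

\begin{proof}
Fix $c$ and $\varphi$, and let $Q_1=Q(B_0)$. A \emph{root} is a node $(t,c')$ of phase $\varphi$, with $t\ge L(B_0)$ and $c'\in Q_1$, whose tile meets $S(c)$. By Lemma \ref{l:reach}(ii), this tile lies in the tile of a node at a nonnegative integer time. That node descends from $(0,c)$ by Proposition \ref{p:tile}. So the tile of a root lies in $S(c)$.

Let $Q'=Q(U^\circ(\rho_0)\operatorname{int}Q_1)$. If the $I$-chain from $(0,c)$ over $x$ has its state in $Q'$ at a sufficiently large time $n$, then $x$ lies in the tile of a root of time at most $n$. Hence these tiles cover all but an exponentially small part of $S(c)$, uniformly in $c$ and $\varphi$.

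Call the roots and their descendants under $I$ \emph{candidates}. The roots that do not descend from other roots have disjoint tiles. Apply \eqref{e:renewal} to each of them. After decreasing $\kappa'\le h$, we find that the number of candidates at time $n+\varphi$ is $e^{h(n+\varphi)}(1/\bar\tau+O(e^{-\kappa'n}))$.

Define $N'_n,P'_n,b'_n$ as in \eqref{e:N}, with $\gamma'$, $n_0'$ and $e^{h(n+\varphi)}$ in place of $\gamma$, $n_0$ and $e^{hn}$. They satisfy \eqref{e:b} with $\kappa'$. At time $n+\varphi$ we select $N'_n$ candidates among those that are \emph{available}, meaning that no ancestor has been selected. Subtracting the descendants of the selected nodes, we see that the number of available candidates is
\begin{equation}\label{e:avail}
e^{h(n+\varphi)}\,b'_n\big(1/\bar\tau+O(\gamma'+e^{-\kappa'n/2})\big).
\end{equation}
This is at least $N'_n$ if $\gamma'$ is small and $n_0'$ is large. The selected nodes have disjoint tiles and define the maps of $I_\varphi$.

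It remains to say which nodes are selected. By Lemma \ref{l:reach}(i), there are words $v$ of arbitrarily large duration such that $F_v(Q_1)\cap\Sigma_0$ contains a dyadic cube $Q_2$. Take $n_0'\ge L(B_0)+\tau(v)$. For $n\geq n_0'$, an available node with state in $Q_2$ descends through $v$ from an available root. By \eqref{e:avail}, there are
$$
O\big(e^{(\kappa'/2-h)\tau(v)}e^{h(n+\varphi)}b'_n\big)
$$
such nodes. This is at most $N'_n$ if $\tau(v)$ is large in terms of $\gamma'$. We select all of them. We fill the remaining places according to a fixed ordering of the branches of duration $n+\varphi$ on the cube of $\cQ_n$ containing $c$. The set $B_1=U^\circ(\rho_0)\operatorname{int}Q_2$ has the required property.
\end{proof}

We take $n_0'$ larger than the generations of $Q_1$ and $Q_2$. The selection up to time $n$ then uses only the cubes and family relations described in Lemma \ref{l:local}. So if $\varphi\in2^{-n}\Z$, the letters of $I_\varphi$ of duration at most $n$ are branches near every point outside $\cW_n$.

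We refer to the letters of $I$ and of the $I_\varphi$ as \emph{parts}, and to the latter as \emph{switches}. The proof of Lemma \ref{l:cut} applies to chains of parts in which the alphabet at each step depends on the past, provided that finitely many dyadic $\varphi$ are used and $\e$ is small in terms of them. From now on $a$ denotes the resulting exponent. It does not depend on the finite set of $\varphi$. Put
$$
\kappa_1=\min(1,h)/2,\qquad\eta=a\kappa_1/10.
$$

\subsection{Patterns}
Let $Q_3=Q(B_1)$. Choose an integer $N>L(B_1)+n_0'$ so large that, from any state, the words over $I$ of duration $N$ that end in $Q_3$ have probability at least $e^{-\eta N}$. This is possible by Lemma \ref{l:reach}(i) and \eqref{e:renewal}. We say that these words have type $\mathsf S$.

If $T^sx$ is near $U(2R)Q_3$, then $x$ visits $B_1$ in every phase during $[s-L(B_1),s]$. Proposition \ref{p:tile} and Lemma \ref{l:switch} then give:
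\begin{equation}\label{e:stop}
\text{no part of a chain over $x$ contains $[s-N,s]$ in its interior.}
\end{equation}

Call a letter of $I$ \emph{long} if its duration is at least $4N$. Let $V$ be the set of words over $I$ whose last letter, and no other, is long. This is a complete prefix code with an exponential tail. The set $V_n$ of its words of duration $n$ has $\gg e^{(h-\eta)n}$ elements for large $n$.

By the choice of $\mathcal B$, there is a nonempty open set $O$ of points whose orbits avoid $\mathcal B$ during $[-5N,0]$. Choose an integer $N'>L(O)+5N$ such that, from any state, some word of duration $N'$ ends in $Q(O)$. We say that these words have type $\mathsf E$. An orbit following such a word makes an \emph{excursion}, that is, it avoids $\mathcal B$ during a fixed subinterval of length $5N$. No chain has a node during an excursion.

For $n$ a multiple of $N$, a \emph{pattern} is a word of type
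$$
\mathsf E\,\mathsf S^{n/N}\,\mathsf E\,\mathsf S^3\,\mathsf E\,\mathsf S.
$$
Its duration is $n+L$, where $L=3N'+4N$. From each state there are $\gg e^{(h-\eta)n}$ patterns, and their endpoints are distinct.

Choose a point of $\Sigma$ with a dense backward orbit. Its leaf is not periodic under the flow. So it lies on a small hypersurface $\Sigma'\subset\Sigma$, transverse to the flow, with the following property for all small $\rho$, all $o,o'\in\Sigma'$ and $|t|\le L$:
\begin{equation}\label{e:iso}
T^t\big(U(10R)B(o,\rho)\big)\cap U(10R)B(o',\rho)\ne\emptyset\quad\Longrightarrow\quad|t|+d(o,o')\ll\rho.
\end{equation}

\subsection{The coding}
Let $n_1<n_2<\cdots$ be multiples of $N$, each large in terms of all earlier choices. Implied constants do not depend on this sequence unless indicated. Fix $k$ and write
$$
n=n_k,\qquad K=2^{\lfloor\kappa_1n\rfloor},\qquad M=\lfloor e^{(h-2\eta)n}\rfloor.
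$$
Note that $K\le M$. Let $C_2$ be a large constant.

Choose a maximal $C_2/K$-separated set of points $o\in\Sigma'$. For each $o$, choose $M$ patterns from $o$ whose endpoints $z$ are $C_2$-separated in $d_U$, and number them by $\nu(z)\in\{1,\ldots,M\}$. Let $f_z$ be the branch of duration $n+L$ taking $o$ to $z$, and define
$$
\cG_z=T^{-n-L}\big(U^\circ(R)f_z(B(o,1/K))\big),\qquad\cG=\bigcup_z\cG_z.
$$
These sets are open and the $\cG_z$ are disjoint, so
\begin{equation}\label{e:G}
\mu(\cG)\asymp e^{-2\eta n}/K.
\end{equation}
By Lemma \ref{l:branch}, the orbit of $x\in\cG_z$ passes within $O(n^d/K)$ of $U(2R)c$ at each node $(s,c)$ of the pattern. So it makes the three excursions and satisfies \eqref{e:stop} for each word of type $\mathsf S$. By \eqref{e:iso}, an orbit spends time $O(1/K)$ in $\cG$ during any interval of length $L$.

Let $Q$ be a cube of $\cQ_{\log_2K}$ and $f$ a branch on $\overline Q$ of integer duration $n'\ge n-L$. We say that $z$ \emph{wants} $f$ if
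\begin{equation}\label{e:want}
T^{t+n'}x\in U(R)f(c)
\end{equation}
for some $x\in\cG_z$, $c\in Q$ and $t\in[0,L]$ with $t+n'\le n+L$.

\begin{lemma}\label{l:want}
For a given $Q$, all instances of \eqref{e:want} have the same $o$, and have $t=t_Q+O(1/K)$ for some $t_Q$. Each $z$ wants $O(1)$ branches on $Q$, and each branch is wanted by at most one $z$.
\end{lemma}

\begin{proof}
Condition \eqref{e:want} implies that $T^{-t}c_Q\in U(10R)B(o,O(1/K))$. So the first claim follows from \eqref{e:iso} if $C_2$ is large.

It also implies that the orbits of $T^{t-n-L}z$ and $T^{-n'}f(c_Q)$ stay within $O(R)$ during $[0,n']$. Since $R$ is small, two nearby points of a leaf whose orbits stay within $O(R)$ in $X$ stay within $O(R)$ in $d_U$. Thus the values at $c_Q$ of the branches of a given duration wanted by $z$ lie in a bounded piece of one leaf, which contains $O(1)$ points of $\Sigma^+$. In the same way, two points $z$ that want the same branch are at bounded $d_U$-distance. They are equal if $C_2$ is large.
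\end{proof}

Let $\theta_k\in[0,1)$ be a parameter, to be chosen below. To a branch on $Q$ wanted by $z$, assign as its \emph{value} the element of $K^{-1}\Z/\Z$ nearest to
$$
\theta_k+\nu(z)/K-t_Q.
$$
By the lemma, on each cube each value occurs at most $M'=C_3\lceil M/K\rceil$ times, for a fixed integer $C_3$.

For each integer $n'\in[n-L,n+L]$, \emph{reserve} $KM'$ words of $V_{n'}$, and give each value to $M'$ of them. There are enough words, since $KM'\ll M$. At a state $c\in Q$, call $w\in V_{n'}$ \emph{wanted} if $F_w(c)=f(c)$ for a wanted branch $f$ of duration $n'$ on $Q$.

Choose a permutation $\varpi_c$ of $V_{n'}$ under which every wanted word is the image of a reserved word carrying the value of its branch. We require $\varpi_c$ to fix the words that are neither wanted nor reserved, and to depend only on the wanted words and their values.

Doing this for all $k$, we obtain a coding $A$ with two kinds of letters:
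\begin{itemize}
\item unreserved words $w\in V$, acting by $c\mapsto F_{\varpi_c(w)}(c)$, where $\varpi_c$ is the identity on durations outside the ranges $[n_k-L,n_k+L]$;
\item pairs $(w,i)$ with $w$ reserved of value $\varphi$ and $i\in I_\varphi$, acting by $c\mapsto F_i(F_{\varpi_c(w)}(c))$.
\end{itemize}
All decisions use only the data in Lemma \ref{l:local}. Hence $A$ is $C_0$-tame, with $C_0$ independent of the sequence $(n_k)$.

Fix a long letter $i$ and a closed cube $Q_*\subset\Sigma_0$ on which $F_i$ is a branch. Put $\Sigma_*=F_i(Q_*)$, and let $\delta_1$ be given by Proposition \ref{p:iso}. By Lemma \ref{l:reach}(i), words over $I$ of some duration $n_*$ that end with $i$ achieve $\delta_1$-transitivity on $\Sigma_*$. They are words over $A$, with the same maps, provided that $n_1-L>n_*$. We require this, so $A$ is $\delta_1$-transitive on $\Sigma_*$.

\begin{lemma}\label{l:reset}
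Let $x\in\cG_z$. Consider an $A$-chain over $x$ that covers $[0,n+L]$. Its part covering the third excursion is a long letter of $I$, which ends a letter of $A$ and has phase $\theta_k+\nu(z)/K+O(1/K)$.
\end{lemma}

\begin{proof}
The first excursion is covered by a long letter or a switch. By \eqref{e:stop}, there is a node in each of the $n/N$ intervals of length $N$ that follow the first word of type $\mathsf E$. So no long letter occurs between the first and the last of these nodes. A switch can only follow a long letter.

It follows that a letter of $A$ starts at a time $t\in[0,N'+3N]$ and that its word $w\in V$, as actually traversed, lasts at least until $N'+n-N$. This word ends no later than the long letter covering the second excursion, hence by time $2N'+n+N$. Thus \eqref{e:want} holds and $w$ is wanted. It is followed by a switch to the stated phase.

By \eqref{e:stop}, the switch ends before the third word of type $\mathsf E$. The words of $V$ that are completed between then and $n+L$ have duration at most $2L<n_1-L$, so they cause no further switch. One of them ends with the long letter covering the third excursion.
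\end{proof}

\subsection{Faithfulness}
It remains to show that the information in Lemma \ref{l:reset} persists for a time comparable to the gap between visits to $\cG$.

\begin{prop}\label{p:faithful}
The numbers $n_k$ and $\theta_k$ can be chosen so that $A$ is faithful.
\end{prop}

\begin{proof}
Let $\e\asymp1/K$ bound the error in Lemma \ref{l:reset}. Put $l=\lfloor c_1e^{2\eta n}\rfloor$, where $c_1>0$ is a small constant. By the choice of $\eta$, we have $\e^a\ll e^{-6\eta n}$. Let $A'$ be the coding built from $n_1,\ldots,n_{k-1}$ alone.

For $x\in\cG_z$, consider the $I$-chain over $x$ of phase exactly $\theta_k+\nu(z)/K$. Let $(t_0,c_0)$ be its last node before the third excursion, so that $|t_0-n|\le L$. The \emph{reference chain} of $x$ consists of the first $l$ letters of the $A'$-chain over $x$ from this node. We extend it by letters of $I$ until it reaches $Q_3$ after a further time of at least $L(B_1)$. This is defined for almost every $x$. We discard two subsets of $\cG$.

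\emph{First subset.} We ask that the extended chain have duration at most $\e^{-2a}$, that its parts be $\e^{0.9}$-regular, and, if $k>1$, that its states stay $\e^{0.9}$ away from $\cW_{n_{k-1}+L}$. By Markov's inequality and Lemmas \ref{l:wall} and \ref{l:cut}, this fails only if $T^{t_0}x$ lies in a set $E$ with $\mu(E)\le C\e^a$. Here $C$ depends on $n_{k-1}$, and $E$ does not depend on $\theta_k$. On average over $\theta_k$, the points of $\cG$ for which it fails have measure at most
$$
\int_{n-L}^{n+L}\mu(\cG\cap T^{-t}E)\,dt\ll\mu(E)/K.
$$
By \eqref{e:G}, this is less than $\mu(\cG)/4$ when $n_k$ is large. We fix $\theta_k$ accordingly.

\emph{Second subset.} At a state $c$, call a word $w\in V$ with $|\tau(w)-n|\le L$ \emph{suspect} if it is reserved, or if $F_w(c)$ is the value at $c$ of the continuation of a wanted branch of duration $\tau(w)$ on a cube whose closure meets $\{T^\sigma c:|\sigma|\le\e\}$. There are $O(1)$ such cubes. So at every state the suspect words have probability $O(Me^{-hn})=O(e^{-2\eta n})$.

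The set $\cG$ is a union of plaques $T^{-n-L}(U^\circ(R)c')$. Each plaque meets the tiles of $O(1)$ possible nodes $(t_0,c_0)$, and these tiles have volume comparable to its own. Hence the reference chain contains a suspect word on a proportion $O(c_1)$ of $\cG$. We choose $c_1$ so that this is at most $1/4$.

Let $\cG^*$ be what remains, so $\mu(\cG^*)\ge\mu(\cG)/2$. We take $n_{k+1}-L>\e^{-2a}$. For $x\in\cG^*$, each letter of the reference chain then acts in the same way in $A$ and in $A'$ near the segment $\{T^\sigma c:|\sigma|\le\e\}$ through its state $c$. It acts there as a single branch. Branches commute with the flow, so they take each segment to the next.

The extension contains a node $(s,c')$ with $T^{s+\sigma}x\in U^\circ(\rho_0)T^\sigma c'\subset B_0$ for all $|\sigma|\le\e$. Let $\tilde x$ be close to $x$, and pull the $\Sigma_0$-coordinate of $T^{s+\sigma}\tilde x$ back along the branches. For each $|\sigma|\le\e$ we obtain an $A$-chain over $\tilde x$. It has the reference letters, its times are shifted by $\sigma$, and its states are close to the shifted reference states. We call these the \emph{shifted chains}.

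By Lemma \ref{l:reset} and Proposition \ref{p:tile}, any $A$-chain over $\tilde x$ that covers $[0,n+L]$ shares its first node after the third excursion with one of the shifted chains. From there on the two coincide.

We now estimate how often this applies. Suppose that $x$ and $T^sx$ lie in $\cG^*$, with $0<s\le l/4$. If $L<s<n-L$, the first excursion of $T^sx$ would fall among the words of type $\mathsf S$ of $x$, which is impossible. If $s>n+L$, the proof of Lemma \ref{l:reset} would put a wanted word into the reference chain of $x$, which is also impossible. So an orbit spends time $O(1/K)$ in $\cG^*$ during any interval of length $l/4$. By \eqref{e:G}, the set
$$
X_k=\{T^sx:\ x\in\cG^*,\ l/4\le s\le l/2\}
$$
has measure $\gg lK\mu(\cG^*)\gg1$.

Let $x\in X_k$ for infinitely many $k$. For each such $k$, the shifted chains over $x$ form a compact family. They cover $[-l/8,l/8]$, their letters are branches near their states, and they differ from one another by $O(\e)$. Every sufficiently long chain over $x$ agrees with one of them on that interval. So the families are nested, and they shrink to a unique two-sided chain. The statement about nearby points $\tilde x$ shows that this chain depends continuously on $x$. These properties pass to the whole orbit of $x$, and by ergodicity they hold on an invariant set of full measure.
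\end{proof}

\subsection{Proof of Theorem \ref{th:flow}}
Isomorphic flows have the same entropy. Conversely, consider two flows of entropy $h$.

The alphabet $A$ and its durations depend only on $h$ and on the parameters
$$
\gamma,\ n_0,\ \gamma',\ n_0',\ \eta,\ N,\ N',\ C_3,\ n_1,\ n_2,\ \ldots
$$
Each of these has only to be sufficiently small or sufficiently large in terms of the earlier choices. So we may use the same values for both flows. The other choices, such as $\Sigma$, the patterns and the $\theta_k$, affect only the maps $F_i$.

By Propositions \ref{p:faithful} and \ref{p:iso}, both flows are then finitarily isomorphic to the same renewal flow $Y_A$. Restricting to the intersection of the two images and composing completes the proof. \qed

\end{document}
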